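\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Bl}{\mathcal{B}\ell}
\newcommand{\bdry}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\Tors}{\operatorname{Tors}}

\title[Seifert forms of concordant knots]{Cut open concordances and the Seifert forms of concordant knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

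\begin{document}

\begin{abstract}
In 1969 Levine showed that concordant knots have algebraically concordant Seifert forms, and that in high dimensions the forms are subject to no other constraint. Livingston asked whether in the classical dimension there are algebraically concordant forms which no pair of concordant knots realizes. We show that there are. Adapting a method of Cochran and Davis, we cut a concordance open along a $3$-manifold and twist by characters of its own Alexander module. We prove that concordant genus one knots are S-equivalent unless they are algebraically slice. For a knot of any genus with a generic irreducible Alexander polynomial we determine, up to S-equivalence, all Seifert forms in its concordance class. As an application, knots of bounded bridge number or unknotting number do not generate the topological concordance group.
\end{abstract}

\maketitle

\section{Introduction}

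Two oriented knots in $S^3$ are \textbf{concordant} if they cobound a locally flat annulus in $S^3\times[0,1]$. Concordance classes form a group $\CC$ under connected sum. Our obstructions hold in this topological setting, while our constructions are smooth.

A \textbf{Seifert matrix} is a square integer matrix $V$ with $\det(V-V^T)=1$. Every Seifert surface of a knot provides one, and the matrices of a fixed knot are \textbf{S-equivalent}, that is, related by congruences and by elementary enlargements and their inverses. Two Seifert matrices $V$ and $V'$ are \textbf{algebraically concordant} if the form $V\oplus -V'$ vanishes on a subgroup of half rank. Levine \cite{Le} proved that concordant knots have algebraically concordant Seifert matrices, and that the converse holds in higher odd dimensions.

Casson and Gordon \cite{CG} showed that the converse fails in $S^3$. By work of Livingston \cite{Liv} and Kim \cite{Kim}, each Seifert matrix with nontrivial Alexander polynomial occurs in infinitely many concordance classes. In these results one is free to choose the knots. The following question, posed by Livingston (see \cite[Chapter 1]{K3}), asks for a failure that no choice of knots can avoid.

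\begin{question}\label{quest}
Are there algebraically concordant Seifert matrices $V_1$ and $V_2$ such that no knot with matrix $V_1$ is concordant to a knot with matrix $V_2$?
\end{question}

The difficulty is that the signature invariants of \cite{CG,COT} are not determined by the Seifert matrix: tying knots into the bands of a Seifert surface changes them. Nevertheless the answer is yes.

\begin{thm}\label{thm:example}
The Seifert matrices
$$V_1=\begin{pmatrix}3&2\\1&3\end{pmatrix}\qquad\text{and}\qquad V_2=\begin{pmatrix}1&2\\1&9\end{pmatrix}$$
are algebraically concordant. If $K_1$ and $K_2$ are knots, of any genus, whose Seifert matrices are S-equivalent to $V_1$ and $V_2$ respectively, then $K_1$ is not concordant to $K_2$.
\end{thm}

We believe that this pair has been suggested before as a test case, and we claim only the obstruction. It is an instance of the following general results.

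\subsection{The Seifert forms in a concordance class}

Let $\Lambda=\Z[t^{\pm1}]$. A knot $K$ has an Alexander module $A(K)$ with a nonsingular Hermitian \textbf{Blanchfield form} $\Bl_K$ valued in $\Q(t)/\Lambda$. These are computed from a Seifert matrix $V$, and we also write $A(V)$ and $\Bl_V$. By Trotter \cite{Tr}, two Seifert matrices are S-equivalent if and only if their Blanchfield forms are isometric.

\begin{defn}
A \textbf{reduction} of a Blanchfield form on $A$ is a form isometric to the one induced on $Q^\perp/Q$, where $Q\subseteq Q^\perp$ is a submodule and $A/Q$ is $\Z$-torsion free.
\end{defn}

Every S-equivalence class contains a nonsingular matrix $V$, possibly empty, which is unique up to rational congruence \cite{Tr}. If $V$ has size $2g$ then $T=V^{-1}V^T$ is an isometry of the skew-Hermitian form $\omega(x,y)=\bar x^T(V-V^T)y$ on $\C^{2g}$. Its eigenvalues are the roots of the Alexander polynomial $\Delta$. Write $\zeta_q=e^{2\pi i/q}$.

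\begin{defn}
A knot is \textbf{stably anisotropic} if, for every prime power $q$ and every $n\ge1$, there is no nonzero $T^n$-invariant subspace of $\Q(\zeta_q)^{2g}$ on which $\omega$ vanishes. An Alexander polynomial is \textbf{admissible} if it is irreducible, has a root on the unit circle, and no quotient of two distinct roots is a root of unity.
\end{defn}

A knot is stably anisotropic if $\Delta$ is admissible, and also if $\Delta$ has degree $2g\ge6$ and the generic Galois group $\Z/2\wr S_g$ (Lemma~\ref{lem:aniso}). For instance $at^2+(1-2a)t+a$ is admissible for all $a\ge2$, since its roots lie on the unit circle and are not algebraic integers.

\begin{thm}\label{thm:main}
Let $K$ be a stably anisotropic knot and $V'$ any Seifert matrix. The following are equivalent.
\begin{enumerate}
\item Some knot concordant to $K$ has a Seifert matrix S-equivalent to $V'$.
\item $\Bl_K$ is a reduction of $\Bl_{V'}$.
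\item Some knot obtained by band summing $K$ with the components of a split unlink has a Seifert matrix S-equivalent to $V'$.
\end{enumerate}
In particular, every knot which is concordant to $K$ and has the same Alexander polynomial is S-equivalent to $K$.
\end{thm}

The closest earlier result that we know is due to Friedl, Kitayama, Lewark, Nagel and Powell \cite{FKLNP}. They express $\Bl_K$ as a subquotient $Q^\perp/Q$ of $\Bl_{K'}$ when there is a \emph{homotopy ribbon} concordance from $K'$ to $K$. Theorem~\ref{thm:main} makes no assumption on the concordance or on $K'$.

To deduce Theorem~\ref{thm:example}, note that $U^TV_2U=V_1$ for $U=\left(\begin{smallmatrix}1&-1\\1/3&2/3\end{smallmatrix}\right)$, so that $V_1\oplus-V_2$ vanishes on the graph of $U$. Both matrices have the admissible polynomial $7t^2-13t+7$. They are not S-equivalent, because $V_1+V_1^T$ presents $\Z/3\oplus\Z/9$ and $V_2+V_2^T$ presents $\Z/27$.

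Some hypothesis on $K$ is needed, as slice knots need not be S-equivalent. We do not know whether anisotropy of $\Bl_K$ is enough in general. Between genus one knots it is.

\begin{thm}\label{thm:genusone}
Two concordant knots of genus one are either both algebraically slice or S-equivalent.
\end{thm}

\subsection{Cut open concordances}

Our method comes from Cochran and Davis \cite{CD}. To study derivatives of slice knots they cut a $4$-manifold with $H_1\cong\Z$ along a dual $3$-manifold $\Sigma$, and twist by characters of the Alexander module of the $4$-manifold. The boundary of the result contains $\Sigma$ and its translate $t\Sigma$, so the unknown manifold $\Sigma$ contributes only a coboundary. They remove that coboundary in two ways. It cancels around any periodic orbit of $t$. When no power of $t$ has a rational eigenvector, its two terms can be separated from each other.

We cut open a concordance in the same manner. Its Alexander module receives the Alexander modules of both ends. If one image is not contained in the other, then some character is trivial on one end and nontrivial on the other, and we show that this cannot happen. For Theorem~\ref{thm:main} we stack copies of the cut open manifold until the character repeats. For Theorem~\ref{thm:genusone} we stack copies until the homological torsion of $\Sigma$ is coprime to that of $t^n\Sigma$.

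The first argument uses the twisted invariants of Kirk and Livingston \cite{KL} and the reduction modulo $p$ of \cite{CG}. Tamulis \cite{Ta} and Collins \cite{Co} obstruct concordance by computing and comparing twisted polynomials of particular knots, including those of the trivial character. The new point here is a degree count that separates the trivial character from all the others for every knot with the given Seifert form.

\subsection{Application to generators of the concordance group}

For a prime $p$ let $r_p(K)$ be the dimension of the first $\F_p$-homology of the double branched cover of $K$.

\begin{thm}\label{thm:sum}
Suppose that $\Delta_K$ is admissible and that $K$ is concordant to $K_1\#\cdots\#K_m$. Then for some $j$ the form $\Bl_K$ is an orthogonal summand of a reduction of $\Bl_{K_j}$, and $r_p(K)\le r_p(K_j)$ for all $p$.
\end{thm}

\begin{cor}\label{cor:bridge}
For any $r$, let $\CC_r\subseteq\CC$ be the subgroup generated by all knots of unknotting number at most $r$ and all knots of bridge number at most $r+1$. Then $\CC/\CC_r$ has infinite rank.
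\end{cor}

For smooth concordance, statements of this kind follow from knot Floer homology \cite{DHST,JMZ}. Those invariants do not descend to $\CC$.

\subsection{Outline of paper}

Section~\ref{sect:cut} sets up the cut open concordance and reduces our theorems to an inclusion of modules. Section~\ref{sect:periodic} treats periodic characters and proves the obstruction in Theorem~\ref{thm:main}, together with Theorem~\ref{thm:sum} and its corollary. Theorem~\ref{thm:genusone} is proved in Section~\ref{sect:genusone}. Section~\ref{sect:suff} contains the construction which completes Theorem~\ref{thm:main}.

\section{Blanchfield forms and cut open concordances}\label{sect:cut}

A subscript $\Q$ denotes tensor product with $\Q$. The module $A=A(K)$ embeds in $A_\Q$. The values of $\Bl_K$ are fractions of elements of $\Lambda$ with primitive denominator, and by Gauss's lemma their classes inject into $\Q(t)/\Q[t^{\pm1}]$. Call these classes \textbf{integral}. We regard $\Bl_K$ as the restriction of the rational form on $A_\Q$. As both forms are nonsingular,
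\begin{equation}\label{eq:selfdual}
A=\{v\in A_\Q:\ \Bl_K(x,v)\text{ is integral for all }x\in A\}.
\end{equation}

We use the following description from \cite{Tr}. If $V$ is nonsingular and $H=\Z^{2g}$, then $A(V)=\Lambda\cdot H\subseteq H_\Q$, with $t$ acting as $T$. The form $\omega$ is the composite of the rational Blanchfield form with a fixed linear functional, and $\Bl_V(x,y)$ is determined by the numbers $\omega(T^kx,y)$. The two forms give the same orthogonal complements of submodules.

\begin{lem}\label{lem:aniso}
If $\Delta_K$ is admissible, or has degree $2g\ge6$ and Galois group $\Z/2\wr S_g$, then $K$ is stably anisotropic.
\end{lem}

\begin{proof}
Put $\K=\Q(\zeta_q)$, and let $\delta$ be the characteristic polynomial of $T^n$. In the admissible case $\delta$ has distinct roots, all conjugate over $\Q$ to one on the unit circle. Every embedding $\K\to\C$ commutes with complex conjugation. An eigenvector for a simple eigenvalue of modulus one is orthogonal to all the other eigenlines, and hence not to itself. Therefore:
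\begin{itemize}
\item[$(*)$] For every nonconstant factor $h$ of $\delta$ over $\K$ there is an embedding $\K\to\C$ under which $h$ has a root of modulus one, and $\omega$ is nonzero on the eigenline of that root.
\end{itemize}
Applying $(*)$ to the characteristic polynomial of a nonzero invariant subspace shows that $\omega$ does not vanish on it.

In the second case the Galois group over the maximal abelian extension of $\Q$ is the commutator subgroup of $\Z/2\wr S_g$. It is transitive on the roots $\lambda_1^{\pm1},\dots,\lambda_g^{\pm1}$, and contains the elements which invert exactly two of the $\lambda_i$. Since $g\ge3$, every quotient of two distinct roots is moved by such an element, so it is not a root of unity. Thus $\delta$ has distinct roots and is irreducible over $\K$. The only nonzero invariant subspace is then $\K^{2g}$, on which $\omega$ is nondegenerate.
\end{proof}

Let $\mu_q$ be the group of $q$th roots of unity. By a \textbf{character} of a $\Lambda$-module we mean a group homomorphism to $\mu_q$, for some prime power $q$.

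\begin{lem}\label{lem:characters}
Let $C$ be a finitely generated $\Lambda$-module with $(t-1)C=C$.
\begin{enumerate}
\item For each prime power $q$, some power of $t$ acts trivially on $C/qC$.
\item For each nonzero $c\in C$ there is a character $\chi$ with $\chi(c)\ne1$.
\item For $p$ prime, a character $C_0\to\mu_p$ of a submodule extends to a character $C\to\mu_q$ for some power $q$ of $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The $\F_p[t^{\pm1}]$-module $C/pC$ has no free summand, so it is finite, and so is $C/p^kC$. This gives (1). For (2) choose a maximal ideal $\mathfrak n$ containing the annihilator of $c$. It contains a prime $p$. By Krull's intersection theorem $c\notin\mathfrak n^kC$ for some $k$, so $c$ is nonzero in the finite group $C/p^kC$. For (3), the Artin--Rees lemma gives a power $q$ of $p$ with $C_0\cap qC\subseteq pC_0$. The character is then defined on a subgroup of $C/qC$, and $\mu_q$ is an injective $\Z/q$-module.
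\end{proof}

Now fix a concordance from $K$ to $K'$, and let $M$ and $M'$ be the zero surgeries on these knots. Surgery along the annulus gives a homology cobordism $Y$ from $M$ to $M'$. Tildes denote infinite cyclic covers. We write
$$A=H_1(\wt M)\xrightarrow{\ i\ }B=H_1(\wt Y)\xleftarrow{\ i'\ }A'=H_1(\wt{M'}).$$
Lemma~\ref{lem:characters} applies to these three modules and to their quotients. It is classical (see \cite{Ke} or the proof of \cite[Theorem 4.4]{COT}) that
\begin{equation}\label{eq:P}
P=\{(x,y)\in A_\Q\oplus A'_\Q:\ i(x)=i'(y)\}
\end{equation}
is its own orthogonal complement for $\Bl_K\oplus-\Bl_{K'}$.

Cap off Seifert surfaces to obtain closed surfaces $F\subseteq M$ and $F'\subseteq M'$. By topological transversality \cite[Chapter 9]{FQ} they cobound a bicollared oriented $3$-manifold $\Sigma\subseteq Y$ dual to the generator of $H^1(Y)$. After adding tubes we may assume that $\Sigma$ is connected.

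\begin{defn}
The \textbf{cut open concordance} $W$ is the result of cutting $Y$ along $\Sigma$, regarded as a fundamental domain in $\wt Y$. We put $W_n=W\cup tW\cup\dots\cup t^{n-1}W$. Thus
$$\bdry W_n=\Sigma\cup X_n\cup X_n'\cup t^n\Sigma,$$
where $X_n\subseteq\wt M$ runs from $F$ to $t^nF$ and $X'_n\subseteq\wt{M'}$ runs from $F'$ to $t^nF'$.
\end{defn}

The work of the next two sections is to verify the hypothesis of the following proposition.

\begin{prop}\label{prop:lattice}
If $A_\Q\to B_\Q$ is injective and $i(A)\subseteq i'(A')$ in $B_\Q$, then $\Bl_K$ is a reduction of $\Bl_{K'}$.
\end{prop}

\begin{proof}
Taking all images in $B_\Q$, put
$$Q=\{y\in A':i'(y)=0\},\qquad N=\{y\in A':i'(y)\in i(A_\Q)\}.$$
Both $A'/Q$ and $A'/N$ are $\Z$-torsion free. The projection of $P$ to $A'_\Q$ is $N_\Q$, and $P\cap A'_\Q=Q_\Q$. Since $P=P^\perp$ we get $Q_\Q=N_\Q^\perp$, and so $N=Q^\perp$.

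Define $\pi:N\to A_\Q$ by $i(\pi y)=i'(y)$. Its kernel is $Q$, and it preserves the forms because $P$ is isotropic. By hypothesis $\pi(N)\supseteq A$. Hence every element of $\pi(N)$ pairs integrally with $A$, and \eqref{eq:selfdual} gives $\pi(N)=A$.
\end{proof}

\section{Cut open concordances and periodic characters}\label{sect:periodic}

If a character of $B$ is fixed by $t^n$, then it takes the same values on the two ends $\Sigma$ and $t^n\Sigma$ of $W_n$. Gluing these ends together gives the $n$-fold cyclic cover of $Y$, with a coefficient system, and only the covers of $M$ and $M'$ remain in the boundary. The characters are defined on $Y$ from the start, so $n$ need not be a prime power. This leads to the following theorem.

\begin{thm}\label{thm:w}
Fix a prime power $q$ and an integer $n\ge1$. There is an abelian group $\WW$, and an element $w_K(\chi)\in\WW$ for each knot $K$ and each $t^n$-invariant character $\chi:A(K)\to\mu_q$, with these properties.
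\begin{enumerate}
\item Given a concordance from $K$ to $K'$ and a $t^n$-invariant character $\psi:B\to\mu_q$, we have $w_K(\psi\circ i)=w_{K'}(\psi\circ i')$.
\item $w_{K_1\#K_2}(\chi)=w_{K_1}(\chi|_{A(K_1)})+w_{K_2}(\chi|_{A(K_2)})$.
\item If $K$ is stably anisotropic and $\chi\neq1$, then $w_K(\chi)\ne w_K(1)$.
\item If $\Delta_K$ is admissible and $\chi\ne1$, then $w_K(\chi)-w_K(1)$ has infinite order.
\end{enumerate}
\end{thm}

We first draw the consequences. By Lemma~\ref{lem:characters}(1), once $q$ is given we may choose $n$ so that every character $B\to\mu_q$ is $t^n$-invariant.

\begin{proof}[Proof of Theorem~\ref{thm:main}, $(1)\Rightarrow(2)$]
Let $K'$ be concordant to $K$. By \eqref{eq:P} the kernel of $A_\Q\to B_\Q$ is an isotropic submodule, so it is zero. Suppose that $i(A)\not\subseteq i'(A')$. Lemma~\ref{lem:characters}(2), applied to $B/i'(A')$, gives a character $\psi$ of $B$ with $\psi\circ i'=1$ and $\psi\circ i\neq1$. Using Theorem~\ref{thm:w}(1) for $\psi$ and then for the trivial character,
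$$w_K(\psi\circ i)=w_{K'}(1)=w_K(1).$$
This contradicts Theorem~\ref{thm:w}(3). So Proposition~\ref{prop:lattice} applies.

If $\Delta_{K'}=\Delta_K$ then comparing ranks gives $Q=0$. The Blanchfield forms are then isometric, which proves the last sentence of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Take $K'=K_1\#\cdots\#K_m$, so that $A'$ is the orthogonal sum of the modules $A_j=A(K_j)$. Put $U_j=\{x\in A:i(x)\in i'(A_j)\}$. By \eqref{eq:P} these submodules are mutually orthogonal. Since $A_\Q$ is simple and its form is nonsingular, at most one $U_j$ is nonzero. We claim that they span $A$.

If not, there are a prime $p$ and a nontrivial character $\chi:A\to\mu_p$ which is trivial on every $U_j$. The module $A/U_j$ embeds in $B/i'(A_j)$. By Lemma~\ref{lem:characters}(3) there are therefore a power $q$ of $p$ and characters $\psi_1,\dots,\psi_m:B\to\mu_q$ such that $\psi_j\circ i=\chi$ and $\psi_j$ is trivial on $i'(A_j)$. Put $f(k)=w_K(\chi^k)$. For $k\in\Z$ and $I\subseteq\{1,\dots,m\}$, apply Theorem~\ref{thm:w}(1) and (2) to $\psi_I=\psi_1^k\prod_{l\in I}\psi_l$. This gives
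$$f(k+|I|)=\sum_{j=1}^m w_{K_j}(\psi_I\circ i'|_{A_j}).$$
The $j$th term on the right does not depend on whether $j\in I$. Summing over $I$ with the sign $(-1)^{|I|}$ yields
$$\sum_{l=0}^m(-1)^l\binom ml f(k+l)=0\qquad\text{for all }k.$$
So $f$, as a function to $\WW\otimes\Q$, is a polynomial in $k$. It is also periodic, and hence constant. Then $f(1)-f(0)$ has finite order, contrary to Theorem~\ref{thm:w}(4). This proves the claim.

Thus $U_j=A$ for some $j$. As before $A_\Q\to B_\Q$ is injective. In the notation of the proof of Proposition~\ref{prop:lattice}, $\pi$ maps $N_j=N\cap A_j$ onto $A$ with kernel $Q_j=Q\cap A_j$. The nonsingular form on $N_j/Q_j\cong A$ is contained in the reduction $Q_j^\perp/Q_j$ of $\Bl_{K_j}$, and so is an orthogonal summand of it.

Finally let $p$ be any prime. Since $A_j/N_j$ is $\Z$-torsion free, $N_j/pN_j$ embeds in $A_j/pA_j$. It also maps onto $A/pA$. The number $r_p(K)=\dim A/(p,t+1)A$ counts the Jordan blocks of $t$ on $A/pA$ with eigenvalue $-1$. This count cannot increase on passing to a submodule or a quotient, so $r_p(K)\le r_p(K_j)$.
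\end{proof}

\subsection{Construction of the invariant}

Let $q$ be a power of $p$ and $\K=\Q(\zeta_q)$. An \textbf{isometric structure} is a finite dimensional $\K$-vector space with a nondegenerate skew-Hermitian form and an isometry $s$. It is \textbf{metabolic} if it has an $s$-invariant subspace $L=L^\perp$, called a \textbf{Lagrangian}. Let $\WW$ be the Witt group of such structures. A structure $H$ which represents zero is itself metabolic. Indeed, if $L\subseteq H\oplus H'$ and $L'\subseteq H'$ are Lagrangians, then so is $\{x\in H:(x,y)\in L\text{ for some }y\in L'\}$.

Let $Z$ be $M$ or $Y$, and let $\chi:H_1(\wt Z)\to\mu_q$ be $t^n$-invariant. Then $\chi$ extends uniquely to the fundamental group of the $n$-fold cyclic cover so as to be trivial on the $n$th power of a meridian. This gives a rank one local system $\K_\chi$ on $\wt Z$ on which $s=t^n$ acts.

We will measure polynomials by their degree modulo $p$. Let $\mathfrak O$ be the localization of $\Z[\zeta_q][s^{\pm1}]$ at the prime $(1-\zeta_q)$. It is a discrete valuation ring with fraction field $\K(s)$ and residue field $\F_p(s)$. The \emph{breadth} of a Laurent polynomial is its top degree minus its bottom degree, and we extend this additively to quotients. Each $h\in\K(s)^\times$ is a constant times a unit of $\mathfrak O$. Define $\deg_ph$ to be the breadth of the residue of that unit. Then $\deg_p$ is additive, vanishes on monomials, and is non-negative on $\K[s^{\pm1}]$.

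\begin{lem}\label{lem:degree}
The space $H_*(\wt Z;\K_\chi)$ is finite dimensional. If $\delta_j$ is the characteristic polynomial of $s$ on $H_j(\wt Z;\K_\chi)$, then $\sum_j(-1)^j\deg_p\delta_j$ does not depend on $\chi$.
\end{lem}

\begin{proof}
Replace $Z$ by a homotopy equivalent finite complex. Let $C_*$ be the twisted chain complex of $\wt Z$, which is finite and free over $\Z[\zeta_q][s^{\pm1}]$. Modulo $1-\zeta_q$ it becomes $C_*(\wt Z;\F_p)$. The exterior of a knot or a concordance is a homology circle, so its infinite cyclic cover has finite dimensional $\F_p$-homology \cite[Assertion 5]{Mi}. By Mayer--Vietoris so does $\wt Z$. Hence $C_*$ is acyclic over $\F_p(s)$. By Nakayama's lemma it is acyclic over $\mathfrak O$, and so over $\K(s)$. This is the first claim.

The Reidemeister torsion $\tau$ of $C_*\otimes\mathfrak O$ is a unit of $\mathfrak O$, and its residue is the torsion of $C_*\otimes\F_p(s)$. So $\deg_p\tau$ is independent of $\chi$. Up to a monomial, $\tau$ is the alternating product of the $\delta_j$ \cite[Assertion 7]{Mi}.
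\end{proof}

We also need Milnor duality \cite[Section 4]{Mi}, in its twisted form \cite[Section 7]{KL}. Let $\wt Z$ be an infinite cyclic cover of a compact oriented $d$-manifold, with a unitary local system pulled back from that manifold, and suppose that the twisted homology of $\wt Z$ and of $\bdry\wt Z$ is finite dimensional. Then cap product with the class of a cutting hypersurface is an isomorphism $H^j(\wt Z)\to H_{d-1-j}(\wt Z,\bdry\wt Z)$ of twisted groups.

It follows that $H(K,\chi)=H^1(\wt M;\K_\chi)$, with the form $\langle\bar a\cup b,[F]\rangle$ and the isometry $s$, is an isometric structure. We define $w_K(\chi)$ to be its class in $\WW$. For the trivial character it is $(\K^{2g},\omega,T^n)$, up to the sign of $\omega$ and inversion of $T$ \cite{Mi,Er}.

\begin{proof}[Proof of Theorem~\ref{thm:w}]
(1) The meridians of $K$ and $K'$ are freely homotopic in $Y$, so $\K_\psi$ and its action of $s$ restrict to the chosen ones on both ends. With these coefficients consider
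$$H^1(\wt Y)\longrightarrow H^1(\bdry\wt Y)\xrightarrow{\ d\ }H^2(\wt Y,\bdry\wt Y),$$
and let $L$ be the image of the first map. It is $s$-invariant. For $a\in H^1(\wt Y)$ and $b\in H^1(\bdry\wt Y)$ we have
$$\langle\bar a\cup b,[F']-[F]\rangle=\pm\langle\bar a\cup db,[\Sigma]\rangle.$$
By Lemma~\ref{lem:degree} and Milnor duality, the right side vanishes for all $a$ exactly when $db=0$. So $L^\perp=\ker d=L$, which proves (1).

(2) Thicken the zero surgeries on $K_1$ and $K_2$ by $[0,1]$, and identify the two surgery solid tori at level $1$, matching their oriented cores. This is the usual cobordism from their disjoint union to the zero surgery on $K_1\#K_2$. Its infinite cyclic cover is homotopy equivalent to the wedge of the covers for $K_1$ and $K_2$. So $\chi$ extends over it and the twisted homology is finite dimensional. The argument for (1) applies.

For the remaining parts let $\delta_\chi$ be the characteristic polynomial of $s$ on $H(K,\chi)$, and write $\delta$ for that of the trivial character. We have $H_3(\wt M;\K_\chi)=0$, and $H_2(\wt M;\K_\chi)\cong H^0(\wt M;\K_\chi)$ by duality. Thus $H_0$ and $H_2$ vanish when $\chi\ne1$, and each has characteristic polynomial $s-1$ when $\chi=1$. Since $H(K,\chi)$ is dual to $H_1(\wt M;\K_{\chi^{-1}})$, Lemma~\ref{lem:degree} gives
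\begin{equation}\label{eq:drop}
\deg_p\delta_\chi=\deg_p\delta-2\qquad(\chi\neq1).
\end{equation}
In particular $\delta$ does not divide $\delta_\chi$.

(3) Suppose that $w_K(\chi)=w_K(1)$, and let $L$ be a Lagrangian of $H(K,1)\oplus-H(K,\chi)$. The subspace $L\cap H(K,1)$ is invariant and isotropic, so it is zero. Thus $L$ embeds in $H(K,\chi)$. The same subspace is the orthogonal complement in $H(K,1)$ of the projection of $L$, so $L$ projects onto $H(K,1)$. Hence $\delta$ divides $\delta_\chi$, contrary to \eqref{eq:drop}.

(4) Here $\delta$ has distinct roots, so by \eqref{eq:drop} it has an irreducible factor $h$ over $\K$ which is prime to $\delta_\chi$. Choose an embedding $\K\to\C$ and a root $z$ of $h$ as in $(*)$ in the proof of Lemma~\ref{lem:aniso}. The signature of the complexified form on the generalized $z$-eigenspace defines a homomorphism $\WW\to\Z$. It takes the value $\pm1$ on $w_K(1)$ and $0$ on $w_K(\chi)$.
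\end{proof}

\subsection{Knots of bounded bridge number or unknotting number}

\begin{lem}\label{lem:J}
For each $g\ge1$ there is a knot $J_g$ with an admissible Alexander polynomial of degree $2g$, with signature $2g$, and with $r_3(J_g)=2g$.
\end{lem}

\begin{proof}
Fix the standard symplectic matrix $\Omega$ of size $2g$. The matrices $V$ with $V-V^T=\Omega$ form a coset of the lattice of symmetric matrices. By the Chinese remainder theorem we may impose the following conditions simultaneously.

Modulo $3$, we ask that $V+V^T\equiv0$. This is possible since $2$ is invertible, and it gives $r_3=2g$.

Modulo $2$, consider the minimal polynomial of an element of order $2^g+1$ in $\overline{\F}_2^\times$. It is palindromic of degree $2g$ and is nonzero at $1$. It lifts to a palindromic integer polynomial with value $1$ at $1$. By Seifert \cite{Se} this is the Alexander polynomial of a Seifert matrix of size $2g$, which we write in a symplectic basis. We ask that $V$ agree with that matrix modulo $2$. Then $\Delta_V$ is irreducible of degree $2g$.

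Modulo $5^e$, for some $e>g(g+1)/2$, we ask that $V$ agree with $\bigoplus_{j=1}^g\left(\begin{smallmatrix}5^j&1\\0&1\end{smallmatrix}\right)$. Then $\Delta_V$ has the same $5$-adic Newton polygon as $\prod_j(5^jt^2+(1-2\cdot5^j)t+5^j)$. Its roots have the distinct valuations $\pm1,\dots,\pm g$, so no quotient of two of them is a root of unity.

Finally add a large multiple of $6\cdot5^e$ times the identity, so that $V+V^T$ is positive definite. As $T$ preserves this form, the roots of $\Delta_V$ lie on the unit circle. Let $J_g$ be any knot with Seifert matrix $V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bridge}]
The invariant $r_3$ is at most the unknotting number \cite{We}. It is also at most $b-1$ for a $b$-bridge knot, whose double branched cover has a Heegaard splitting of genus $b-1$. So the generators of $\CC_r$ and their inverses have $r_3\le r$.

We show that the knots $J_g$ with $2g>r$ are independent in $\CC/\CC_r$. In a nontrivial relation we may assume that some $J_g$ has a positive coefficient. Then $J_g$ is concordant to a connected sum of copies of $-J_g$, copies of $\pm J_h$ with $h\ne g$, and knots with $r_3\le r$. Consider the summand provided by Theorem~\ref{thm:sum}. It has $r_3\ge2g>r$. It is not $\pm J_h$, since $\Delta_{J_g}$ does not divide $\Delta_{J_h}$. So it is $-J_g$, and comparing ranks gives $\Bl_{J_g}\cong\Bl_{-J_g}$. This is impossible, as the signatures are $2g$ and $-2g$.
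\end{proof}

\section{Cut open concordances between genus one knots}\label{sect:genusone}

A genus one knot has $\Delta=at^2+(1-2a)t+a$ with $a=\det V$. It is algebraically slice exactly when $1-4a$ is a square. If $1-4a$ is a positive non-square, its square root may lie in $\Q(\zeta_q)$, and then $w_K(1)=0$. So periodic characters alone do not prove Theorem~\ref{thm:genusone}. Instead we keep $W_n$ cut open and work in a local ring at the offending character.

The contradiction will come from the following lemma, whose proof we postpone to the end of the section. Let $\OO$ be a regular local ring of dimension two with an involution, and let $\kappa$ be its residue field. For a nonzero element $D=\overline D$ of $\OO$, let $S_D$ be the ring obtained by inverting all elements coprime to $D$. It is a principal ideal domain with involution, whose nonzero primes are the prime factors of $D$.

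\begin{lem}\label{lem:parity}
Let $\Sigma$ be a compact connected oriented $3$-manifold bounded by two tori $F$ and $F'$, with a rank one unitary local system over $\OO$. Suppose that $H_*(F';\OO)=0$, and that $H_*(F;\OO)$ is a single copy of $\kappa$ in degree zero. If $D$ annihilates $\Tors H_1(\Sigma;\OO)$, then the linking form on $\Tors H_1(\Sigma;S_D)$ is not metabolic.
\end{lem}

The boundary is acyclic over $S_D$, so this linking form is nonsingular. We count the zero form as metabolic.

\begin{proof}[Proof of Theorem~\ref{thm:genusone}]
Suppose that $K$ and $K'$ are concordant, of genus one, and not algebraically slice. Their Alexander polynomials are irreducible, and are equal by the Fox--Milnor condition. If $a=1$ then the quadratic form of each Seifert matrix has discriminant $-3$, and so is $SL_2(\Z)$-equivalent to $\pm(x^2+xy+y^2)$. The signature fixes the sign, so the matrices are congruent. Assume now that $a\ne1$. The roots $\lambda^{\pm1}$ of $\Delta$ are then not roots of unity. So for each $n\ge1$ the number $\lambda^n$ differs from its Galois conjugate $\lambda^{-n}$, and is irrational.

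Let $E$ be the $\Delta$-primary summand of $B_\Q$, and let $B_E$ be the image of $B$ under projection to $E$. No power of $t$ preserves a line in the rational vector space $E$. Since $A_\Q$ and $A'_\Q$ are simple, \eqref{eq:P} shows that they embed in $E$ as the same plane $\Pi$, and that the two Blanchfield forms agree there. It suffices to prove that $A=A'$ in $\Pi$. By symmetry, suppose that $A'\not\subseteq A$. Lemma~\ref{lem:characters}(2) gives a power $q$ of a prime $p$ and a character $\chi:B_E\to\mu_q$ which is trivial on $A$ and nontrivial on $A'$.

Choose $F$ and $F'$ to be tori. Since $A'/pA'\neq0$, the prime $p$ does not divide $a$, and both Seifert matrices are invertible modulo $p$. These matrices and their transposes describe the inclusions of the two ends into $X_1$ and $X'_1$ on first homology. Therefore
\begin{equation}\label{eq:product}
H_*(X_n,F;\F_p)=0=H_*(X_n',F';\F_p).
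\end{equation}
For the same reason $H_1(F')$ generates $A'/pA'$, and hence $A'/qA'$. So $\chi$ is nontrivial on $H_1(F')$. The first homology of each translate of $F$ or $F'$ spans $\Pi$.

\smallskip
\emph{Step 1: separating the two ends.} Let $G_0$ be the image of $H_1(\Sigma)$ in $B_E$. Give group rings over $\C$ the involution which conjugates scalars and inverts group elements. Choose a nonzero $D=\overline D\in\C[G_0]$ which annihilates $\Tors H_1(\Sigma;\C[G_0])$. The edges of the Newton polytope of $D$ determine a finite set of lines through the origin of $E$. No line is periodic under $t$, so for large $n$ this set is disjoint from its image under $t^n$. Fix such an $n$.

Let $G$ be the image of $H_1(W_n)$ in $B_E$. It is finitely generated and free abelian, and contains $G_0$ and $t^nG_0$. Put $R=\C[G]$, and let $D'\in R$ be the image of $D$ under the map induced by $t^n:G_0\to G$. The ring $R$ is free over $\C[G_0]$ and over $\C[t^nG_0]$. So $D$ annihilates $\Tors H_1(\Sigma;R)$, and $D'$ annihilates $\Tors H_1(t^n\Sigma;R)$. The Newton polytope of a product is the Minkowski sum of those of the factors, and each edge of a summand is parallel to an edge of the sum. By the choice of $n$, a common factor of $D$ and $D'$ is therefore a monomial. That is, $D$ and $D'$ are coprime in $R$.

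\smallskip
\emph{Step 2: the local ring.} The subgroup $G\cap\Pi$ is a rank two summand of $G$. Choose a basis $g_1,g_2$ for it such that, in multiplicative notation, $H_1(F)$ has a basis $g_1^{d_1},g_2^{d_2}$. The ideal
$$\mathfrak m=\big(g_1-\chi(g_1),\ g_2-\chi(g_2)\big)\subseteq R$$
is a prime of height two and is preserved by the involution. Let $\OO=R_{\mathfrak m}$, and let $S=S_D$.

Since $\chi$ is trivial on $H_1(F)$, the number $\chi(g_j)$ is a simple root of $z^{d_j}-1$. So $g_1^{d_1}-1$ and $g_2^{d_2}-1$ generate the maximal ideal of $\OO$. The chain complex of $F$ is the Koszul complex on these two elements, and $H_*(F;\OO)$ is $\kappa$ in degree zero. Some $g\in H_1(F')$ has $\chi(g)\ne1$. Then $g-1$ is a unit of $\OO$, and $H_*(F';\OO)=0$. By Lemma~\ref{lem:parity},
\begin{equation}\label{eq:notmetabolic}
\text{the linking form on }\Tors H_1(\Sigma;S)\text{ is not metabolic.}
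\end{equation}

\smallskip
\emph{Step 3: the rest of the boundary.} The groups $H_1(X_n)$ and $H_1(X_n')$ map into $G\cap\Pi$. So modulo $\mathfrak m$ the coefficient systems on $X_n$ and $X'_n$ are given by $\chi$, and are defined over $\Z[\zeta_q]$. By \eqref{eq:product} the $\chi$-twisted chain complexes of $(X_n,F)$ and $(X'_n,F')$ are acyclic modulo $1-\zeta_q$. By Nakayama's lemma they are acyclic over $\Q(\zeta_q)$, and hence over $\kappa$. By Nakayama's lemma again the two pairs are acyclic over $\OO$.

It follows that $F$, $F'$, $X_n$ and $X_n'$ are acyclic over $S$. So are $t^nF$ and $t^nF'$, because no height one prime of $R$ contains $g-1$ and $h-1$ for independent $g,h\in G$. By Mayer--Vietoris,
$$H_1(\bdry W_n;S)=H_1(\Sigma;S)\oplus H_1(t^n\Sigma;S).$$
By Step 1, $D'$ is a unit of $S$, so the second summand is torsion free. Thus the linking form of $\bdry W_n$ over $S$ is that of $\Sigma$, up to orientation.

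\smallskip
\emph{Step 4: the interior.} This step follows \cite[Section 3]{CD}. The group $\Gamma=B_E\rtimes\Z$ is a poly-torsion-free-abelian quotient of $\pi_1(Y)$, so $\Q[\Gamma]$ is an Ore domain. Since $H_*(Y,M;\Q)=0$ and $M$ has first Betti number one, the homology of $Y$ with $\Q[\Gamma]$ coefficients is torsion \cite[Propositions 2.10 and 2.11]{COT}. The $\Q[\Gamma]$-valued intersection form therefore vanishes. That is, any two compact $2$-cycles in the $\Gamma$-cover of $Y$ have intersection number zero. The $G$-cover of $W_n$ is a codimension zero submanifold of that cover. So the intersection form on $H_2(W_n;R)$ is zero, and so is the one on $H_2(W_n;S)$.

Take coefficients in $S$. By duality over the fraction field, the image of $H_2(W_n)\to H_2(W_n,\bdry W_n)$ is torsion. Hence a relative class with torsion boundary is itself torsion, and
$$\Tors H_2(W_n,\bdry W_n)\xrightarrow{\ \bdry\ }\Tors H_1(\bdry W_n)\xrightarrow{\ \iota\ }\Tors H_1(W_n)$$
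is exact. Over the principal ideal domain $S$ the outer terms are dual under the linking pairing, and $\bdry$ is adjoint to $\iota$. Thus $(\operatorname{im}\bdry)^\perp=\ker\iota=\operatorname{im}\bdry$, and the linking form of $\bdry W_n$ is metabolic. By Step 3 this contradicts \eqref{eq:notmetabolic}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:parity}]
All modules are finitely generated over $\OO$. Let $C^\vee$ denote $\Ext^1(C,\OO)$ with the conjugate module structure. Call a torsion module \emph{pure} if it has no nonzero submodule of finite length. We use the following standard facts; see \cite[Theorems 1.3.3 and 3.3.10]{BH}.
\begin{itemize}
\item If $C$ has finite length then $C^\vee=0$, and $\Ext^2(C,\OO)$ has the same length as $C$.
\item Pure modules have $\Ext^2(C,\OO)=0$, and $C\mapsto C^\vee$ is an exact duality on them.
\item If $C$ is torsion free then $C^{**}$ is free, and $e(C)=\len(C^{**}/C)$ is finite. Hence $\Ext^2(C,\OO)=0$ and $\len C^\vee=e(C)$.
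\end{itemize}

The manifold $\Sigma$ is homotopy equivalent to a $2$-complex of Euler characteristic zero. Also $H_0(\Sigma;\OO)=0$, since it is a quotient of $H_0(F';\OO)$. So the chain complex of $\Sigma$ is homotopy equivalent to a complex $\Phi:\OO^r\to\OO^r$ in degrees two and one. Put $H=H_1(\Sigma;\OO)=\coker\Phi$. By duality $H'=H_1(\Sigma,\bdry\Sigma;\OO)$ is the cokernel of the conjugate transpose $\Phi^*$. The sequence of the pair gives
\begin{equation}\label{eq:j}
0\longrightarrow H\xrightarrow{\ j\ }H'\longrightarrow\kappa\longrightarrow0.
\end{equation}

Let $H_f\subseteq H_t\subseteq H$ be the largest submodule of finite length and the torsion submodule. Put $H_c=H_t/H_f$, which is pure. Use the same notation for $H'$. Since $j$ is injective, it induces injections on the three successive quotients. Let $\ell_f$, $\ell_c$ and $\ell_0$ be the lengths of their cokernels, in this order. By \eqref{eq:j},
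$$\ell_f+\ell_c+\ell_0=1.$$
The torsion free quotients have the same double dual, so $\ell_0=e(H/H_t)-e(H'/H'_t)$.

The module $\ker\Phi$ is free, because $\OO$ has global dimension two. Computing with the resulting resolution of $H$, we find that $H^\vee$ is the kernel of a map from $\coker\Phi^*$ to a free module. As $H^\vee$ is torsion, $H^\vee=H'_t$. The long exact sequence for $\Ext$ now gives
$$0\longrightarrow(H/H_t)^\vee\longrightarrow H'_t\longrightarrow H_c^\vee\longrightarrow0.$$
The left term has finite length and the right term is pure. Therefore $H'_c=H_c^\vee$ and $\len H'_f=e(H/H_t)$. Exchanging $\Phi$ and $\Phi^*$ gives $\len H_f=e(H'/H'_t)$. So $\ell_f=\ell_0$, which forces $\ell_c=1$. In other words $j$ induces an injection
$$j_c:H_c\longrightarrow H_c^\vee$$
whose cokernel has length one. Over $S_D$ this map is the adjoint of the linking form.

Suppose that the linking form has a submodule $L_0=L_0^\perp$. A pure module annihilated by $D$ embeds in its localization over $S_D$, so we may put $L=L_0\cap H_c$. Both $L$ and $H_c/L$ are pure. The map $j_c$ carries the exact sequence $0\to L\to H_c\to H_c/L\to0$ to its dual, inducing
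$$\alpha:L\longrightarrow(H_c/L)^\vee\qquad\text{and}\qquad\beta:H_c/L\longrightarrow L^\vee,$$
and $\beta=\alpha^\vee$. These assertions may be checked over $S_D$, where they say that $L_0$ is isotropic and that the form is Hermitian. Over $S_D$ both maps are isomorphisms, so they are injective with cokernels of finite length. Dualizing $\alpha$ identifies $\coker\beta$ with the conjugate of $\Ext^2(\coker\alpha,\OO)$. So the two cokernels have the same length. By the snake lemma $\coker j_c$ has even length, a contradiction.
\end{proof}

\section{A sufficient condition for a Seifert form to occur in a concordance class}\label{sect:suff}

A knot obtained by band summing $K$ with the components of a split unlink is smoothly concordant to $K$. So (3) implies (1) in Theorem~\ref{thm:main}. It remains to show that (2) implies (3), and for this no hypothesis on $K$ is needed.

\begin{prop}\label{prop:realize}
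Let $K$ be any knot, and suppose that $\Bl_K$ is a reduction of $\Bl_{V'}$. Then some knot obtained by band summing $K$ with the components of a split unlink has a Seifert matrix S-equivalent to $V'$.
\end{prop}

We regard a Seifert matrix as a bilinear form $\theta$ on a lattice $H$, and take orthogonal complements with respect to the unimodular form $\omega=\theta-\theta^T$. Say that $\theta$ \textbf{compresses} to $\theta_0$ if there is a summand $L\subseteq L^\perp$ of $H$ with $\theta(L,L^\perp)=\theta(L^\perp,L)=0$, such that the form induced on $L^\perp/L$ is isomorphic to $\theta_0$. This relation is transitive.

\begin{lem}\label{lem:compress}
If $\theta$ compresses to $\theta_0$, and $\theta_1$ is S-equivalent to $\theta_0$, then some form S-equivalent to $\theta$ compresses to $\theta_1$.
\end{lem}

\begin{proof}
An elementary enlargement adjoins basis vectors $u$ and $v$, with $\theta(v,u)=1$ and $\theta(x,v)=\xi(x)$ for a functional $\xi$ on the old lattice. All other new values are zero. There is also the transposed move, which is handled in the same way. An enlargement compresses to the original form, using $L=\Z u$.

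It suffices to treat a single move. If $\theta_0$ is an enlargement of $\theta_1$, use transitivity. If $\theta_1$ is the enlargement of $\theta_0$ by $\xi$, pull $\xi$ back to $L^\perp$, extend it to $H$, and enlarge $\theta$ by the resulting functional. That functional vanishes on $L$, so the enlarged form compresses along $L$ to $\theta_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
We may take $V'$ to be nonsingular, with lattice $H$ and isometry $T$. Let $Q\subseteq A(V')=\Lambda\cdot H$ give the reduction, and put $L=Q_\Q\cap H$. Then $L^\perp=Q_\Q^\perp\cap H$. We have $V'(x,y)=\omega(x,(1-T)^{-1}y)$, and both $Q_\Q$ and $Q_\Q^\perp$ are $T$-invariant. So $V'$ compresses to a nonsingular Seifert form $\theta_0$ on $L^\perp/L$. The Alexander module $\Lambda\cdot(L^\perp/L)$ of $\theta_0$ is contained in $Q^\perp/Q$, and the two have the same rational Blanchfield form. By \eqref{eq:selfdual} they are equal. By Trotter's theorem $\theta_0$ is S-equivalent to the Seifert form $\theta_1$ of a Seifert surface $F_1$ for $K$. By Lemma~\ref{lem:compress}, some form $\theta$ which is S-equivalent to $V'$ compresses to $\theta_1$.

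Write $H$ and $L$ now for the lattice of $\theta$ and the compressing summand. Split $L^\perp=L\oplus H_1(F_1)$. The orthogonal complement of $H_1(F_1)$ in $H$ has a symplectic basis $u_1,v_1,\dots,u_l,v_l$ in which the $u_k$ form a basis of $L$. Put $F_1$ in disk-band form and attach $l$ further pairs of bands, corresponding to this basis. Take the $u_k$-bands to be untwisted, unknotted, and split from each other and from the bands of $F_1$. The Seifert form of the new surface agrees with $\theta$ on $L^\perp$, and has the same skew-symmetric part. So the difference is a symmetric form supported on the rows and columns of the $v_k$. It can be removed by twisting the $v_k$-bands and clasping them with other bands.

The boundary $K'$ of the resulting surface has Seifert form $\theta$. Cutting the $l$ bands $v_1,\dots,v_l$ turns $K'$ into the split union of $K$ and an $l$-component unlink. This proves the proposition, and with it Theorem~\ref{thm:main}.
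\end{proof}

\end{document}
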